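\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}

\newcommand{\Einf}{\mathcal{E}_\infty}
\newcommand{\F}{\mathbb{F}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\X}{\mathbb{X}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\perf}{\mathrm{perf}}
\newcommand{\et}{\mathrm{et}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Cts}{Cts}
\DeclareMathOperator{\Ext}{Ext}
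\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Maps}{Maps}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\colim}{colim}

\title{A classification of $\Einf$ structures on localized Morava $E$-theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify the $\Einf$ structures on the ring spectrum $L_{K(n-1)}E_n$, for every prime and every $n\ge2$. They correspond to certain $p$-divisible groups over $k((u_{n-1}))$, whose identity component is either the formal group of $L_{K(n-1)}E_n$ or its top exterior power. Each structure is determined by a single power operation. We also compute all homotopy groups of the moduli space of these structures in terms of Galois cohomology.
\end{abstract}

\maketitle
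\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

By the theorem of Goerss, Hopkins and Miller \cite{GH}, a formal group of finite height over a perfect field determines its Morava $E$-theory as an $\Einf$ ring. Imperfect fields appear as soon as one moves between heights. Let $E_n$ be the $E$-theory of a formal group of height $n\ge2$ over a perfect field $k$ of characteristic $p$, with universal deformation $\G^u$. The spectrum $LE=L_{K(n-1)}E_n$ has
\[ \pi_0LE=Wk((u_{n-1}))^\wedge_p[[u_1,\dotsc,u_{n-2}]], \]
and its formal group reduces to one of height $n-1$ over $k((u_{n-1}))$. VanKoughnett gave a modular interpretation of this ring, and proved that $L_{K(1)}E_2$ has $\Einf$ structures other than the one inherited from $E_2$ \cite[Theorems 1.1 and 1.3]{V}. He left the higher heights open.

In this paper we find all the $\Einf$ structures on $LE$, at all heights and primes. The answer depends only on one property of the residue field. Let $F$ be any field of characteristic $p$ with $[F:F^p]=p$, and let $\HH$ be a one-dimensional formal group of finite height $h$ over $F$. The exterior power $\Lambda^q\HH$ has dimension $\binom{h-1}{q-1}$. It is therefore one-dimensional in two cases: $\Lambda^1\HH=\HH$, and $\Lambda^h\HH$, which has height one. The cases coincide if $h=1$.

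\begin{definition}
Let $q\in\{1,h\}$. A \textbf{nondegenerate extension of type $q$} is a $p$-divisible group $\X$ over $F$, with an isomorphism $\X^0\cong\Lambda^q\HH$, such that $\X^\et$ has height one and the scheme $\X[p]\smallsetminus\X^0[p]$ is reduced. We write $\N_q(F,\HH)$ for the set of isomorphism classes of these.
\end{definition}

\begin{thm}\label{main LE}
Let $F=k((u_{n-1}))$ and let $\HH$ be the reduction of the formal group of $LE$. Equivalence classes of $\Einf$ rings whose underlying homotopy commutative ring spectrum is $LE$ are in bijection with
\[ \coprod_{q\in\{1,\,n-1\}}\N_q(F,\HH)/\Aut(F,\HH). \]
Both types occur, and the localization of the $\Einf$ ring $E_n$ corresponds to the type $1$ extension $\G^u[p^\infty]\otimes F$. Two $\Einf$ structures with the same power operation
\[ P:\pi_0LE\to LE^0(B\Sigma_p)/(\mathrm{transfers}) \]
are equivalent.
\end{thm}

We deduce this from a computation of a moduli space. Let $\M(F,\HH)$ be the space of even periodic $\Einf$ rings $A$ such that $\pi_0A$ is a complete regular local ring of dimension $h$ with maximal ideal $I_h=(p,v_1,\dotsc,v_{h-1})$, equipped with an identification of the residue field and its formal group with $(F,\HH)$. Over a perfect field the analogous space is contractible.

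\begin{thm}\label{main moduli}
If $[F:F^p]=p$, there is a bijection, natural for isomorphisms of $(F,\HH)$,
\[ \pi_0\M(F,\HH)\cong\coprod_{q\in\{1,h\}}\N_q(F,\HH). \]
Let $\X$ have type $q$, and let $\LL=\Hom(T_p\X^\et,\Z_p)$, a rank one representation of the absolute Galois group $G_F$. The component of $\X$ has
\[ \pi_{q+1}\cong H^1_{cts}(G_F,\LL),\qquad \pi_{q+2}\cong H^0(G_F,\LL), \]
and all its other homotopy groups vanish.
\end{thm}

The hypothesis $[F:F^p]=p$ is used in an essential way. We do not classify the $\Einf$ structures on the lower localizations $L_{K(t)}E_n$ with $t<n-1$.

\subsection{Other approaches}

The argument of \cite{V} realizes Frobenius lifts on $Wk((u_1))^\wedge_p$ by $K(1)$-local obstruction theory, and distinguishes two of them by a calculation. At height one, the algebra behind our classification is also classical. Frobenius lifts are generically ordinary \cite{MS}, and ordinary lifts have canonical multiplicative coordinates and an associated $p$-divisible group (see Katz's appendix to \cite{Del}, and \cite{Moc}). Section 3 extends these ideas to all heights, where two types appear.

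Lurie \cite{Ell} attaches an $\Einf$ ring to a nonstationary one-dimensional $p$-divisible group, and $LE$ with its usual structure is an example. This description is used in \cite{BMR}, and the power operations of the usual structure are studied in \cite{Wu}. In type $1$, then, the passage from $p$-divisible groups to $\Einf$ rings is Lurie's idea. The new point is the converse: an arbitrary $\Einf$ structure produces a $p$-divisible group, of one of two types, and is determined by it.

Our obstruction theory is the standard one built from power operations \cite{GH,RezkK,Bal}. To compute its groups we use the cofreeness of the Lubin--Tate ring, due to Burklund, Schlank and Yuan \cite{BSY} and to Rezk \cite{RezkW}. The homotopy groups in type $h$ are relatives of the group $\Z_p$ in degree $h+1$ of the strict units of $E$-theory, computed in \cite{BSY}, and by $\Ext$ calculations at height two in \cite{RezkS}.

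\subsection{Outline of the paper}

Section 2 collects background. In sections 3 and 4 the field $F$ is separably closed. Section 3 classifies the possible power operations and realizes each of them. Section 4 shows that the realization is unique and computes its automorphisms. Section 5 translates the result into $p$-divisible groups, descends to general $F$, and proves the two theorems.

\subsection{Notation}

We fix $p$ and $h\ge1$. Algebras in spectra are $\Einf$, and their tensor products and colimits are $K(h)$-local. We write $A_0=\pi_0A$.

$\Gamma$ is the Honda formal group of height $h$ over $\F_p$, and $E$ is its Morava $E$-theory. The maximal ideal of $E_0=\Z_p[[u_1,\dotsc,u_{h-1}]]$ is $\m$. Modules are tensored over $E_0$, and ``complete'' means $\m$-adically complete. We abbreviate $V[[u_1,\dotsc,u_{h-1}]]$ to $V[[u]]$.

$R^\perf$ is the colimit of $R$ along Frobenius, and $\Cts(Y,-)$ denotes continuous functions on a profinite set $Y$. The group $\Lambda^h\HH$ is defined over $F^\perf$ by Dieudonn\'e theory, and descends uniquely to $F$ because it has height one.

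\section{Background on homotopy theory}

\subsection{Flat rings}

\begin{definition}
A \textbf{flat ring} is an even periodic $K(h)$-local $\Einf$ ring $A$ on whose homotopy $p,v_1,\dotsc,v_{h-1}$ is a regular sequence. Its \textbf{residue pair} is the ring $\kappa(A)=A_0/I_h$ together with its formal group. We write $\M(R,\HH)$ for the space of flat rings with residue pair identified with $(R,\HH)$.
\end{definition}

For a field this agrees with the definition in the introduction. Flat rings are Landweber exact, so a map of homotopy ring spectra between them amounts to a ring map on $\pi_0$ and an isomorphism of formal groups \cite[\S2]{HS}.

We use the following form of the Goerss--Hopkins--Miller theorem \cite[\S5]{Ell}, \cite[\S2]{BSY}. The $E$-algebra structures on a flat ring $B$ form a discrete space, the set of isomorphisms over $\kappa(B)$ between its formal group and $\Gamma$. For each perfect $\F_p$-algebra $R$ there is a flat $E$-algebra $E(R)$ with
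\[ E_0(R):=\pi_0E(R)=W(R)[[u]],\qquad \Maps_E(E(R),B)\simeq\Hom(R,B_0/\m) \]
for all $K(h)$-local $E$-algebras $B$. So a flat $E$-algebra with perfect residue ring $R$ is $E(R)$, and $E(-)$ preserves pushouts.

If $A$ is a flat $E$-algebra, $A_0$ is \textbf{pro-free}, that is, the completion of a free module. A map of pro-free modules, over $E_0$ or $E_0/p$, is split injective or split surjective if it is injective or surjective mod $\m$ \cite[Appendix A]{HS}. If the reduction of a complex of pro-free modules has homology in only one degree, then so does the complex, and its homology is pro-free with the expected reduction.

\subsection{Eilenberg--Mac Lane spaces}

Let $1\le j\le h$. By \cite{RW} and \cite[\S\S2--3]{HL}, $E^*B^{j+1}\Z_p$ is an even power series ring, and
\[ \G_j=\Spf E^0B^{j+1}\Z_p \]
is a connected $p$-divisible group, the $j$th exterior power of the universal deformation $\G_1$. This holds naturally for all formal groups of height $h$ over perfect fields. The ring $E^*B^j\Z/p^i$ is even and represents $\G_j[p^i]$, and by \cite[\S5.4]{HL} the Eilenberg--Moore map
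\begin{equation}\label{EM}
E\otimes_{E^{B^j\Z/p^i}}E\longrightarrow E^{B^{j-1}\Z/p^i}
\end{equation}
is an equivalence. We write $\Gamma_j$ for the special fiber of $\G_j$ and $\Omega_j$ for its cotangent space at the origin. Put $\omega=\Omega_1=\pi_2E$.

For $q\in\{1,h\}$ we write $\T=B^{q+1}\Z_p$ and choose a coordinate, $E^0\T=E_0[[z]]$.

\subsection{Power operations}

The following facts are due to Ando, Hopkins, Strickland and Rezk \cite{AHS,Str,RezkC,RezkK}.

\begin{enumerate}[(P1),leftmargin=*]
\item The ring $S_r=E^0B\Sigma_{p^r}/(\mathrm{transfers})$ is finite free over $E_0$. It classifies isogenies $g:G\to G'$ between deformations of $\Gamma$ that lift $\Frob^r$. Its $E_0$-algebra structure classifies $G$, and a second map $t:E_0\to S_r$ classifies $G'$. The additive power operations form a ring $\D=\bigoplus_rS_r^\vee$. A $\D$-module is an $E_0$-module $N$ with linear maps $g^*:N_{G'}\to N_G$, compatible with composition and base change. In particular, $\D$-modules can be tensored over $E_0$. A \textbf{$\D$-ring} is a commutative algebra for this tensor product.

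\item Put $S=S_1$. The universal isogeny gives a $t$-semilinear map $P:N\to S\otimes N$. The ring $\D$ is generated by $E_0$ and $S^\vee$, so submodules and homomorphisms are detected by $P$.

\item The operation $P$ multiplies a generator of $\omega$ by the derivative $\alpha\in S$ of the universal isogeny. The quotient $S/\alpha=E_0/p$ classifies Frobenius. For a flat $E$-algebra $A$, the ring $A_0$ is a $\D$-ring with
\[ P(a)\equiv a^p\pmod\alpha. \]

\item The free $E$-algebra $Q$ on a set of classes of degree zero is flat, and $\pi_0Q$ is a completed polynomial ring. It is free on the given classes among complete $p$-torsion-free $\D$-rings satisfying the congruence in (P3). For one generator, make $\kappa(Q)$ a Hopf algebra by declaring the generator primitive. Its graded dual is then polynomial, and its primitives are $\D/\m\D$.
\end{enumerate}

We write $\varphi:N/p\to N/p$ for $P$ mod $\alpha$. It also acts on $N/\m$. Since $[p]=\Frob^h$ on $\Gamma$, multiplication by $p$ is a self-isogeny of every deformation as in (P1), commuting with all the others. It defines a central element $\Psi\in\D$. This acts on $N/\m$ as $\varphi^h$, and on $\D$-rings by $E_0$-algebra maps.

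For a $p$-typical coordinate $x$ on $\G_1$, the ring $S$ is the $\F_p^\times$-invariant part of $E_0[[x]]/([p](x)/x)$, and $\alpha$ is a unit multiple of $x^{p-1}$. The expansion $[p](x)/x=p+u_1x^{p-1}+\dotsb$ gives
\[ p=\alpha\beta,\qquad \beta\equiv(\text{unit})\cdot u_1\pmod\alpha. \]
So for $h\ge2$, $S$ is regular local with parameters $\alpha,\beta,u_2,\dotsc,u_{h-1}$. For $h=1$, $S=\Z_p$ and $\beta$ is a unit. Let $\n$ be the maximal ideal of $S$.

For $q\in\{1,h\}$, write
\[ P(z)=\Phi(z)=J_qz+\dotsb\in S[[z]],\qquad \Psi(z)=\lambda z+\dotsb\in E_0[[z]]. \]
By naturality these are homomorphisms of formal groups, lifting $\Frob$ and $\Frob^h$. For $q=1$ we have $J_1=\alpha$ and $\lambda=p$. The height one group $\G_h$ has a unique subgroup of order $p$ and has endomorphism ring $\Z_p$. So $J_h$ is a unit multiple of $p$, and in both cases $0\ne\lambda\in p\Z_p$.

The $\D$-module $\Omega_q[1/p]$ is invertible, since derivatives of isogenies are invertible after inverting $p$. Let $A$ be a flat $E$-algebra whose module $\widehat\Omega_A$ of completed differentials of $A_0$ over $E_0$ is torsion-free. This is a $\D$-module via $P(a\,db)=P(a)\,dP(b)$, and $dP(b)$ is divisible by $\alpha$ by (P3). By (P2),
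\[ M(A)=\omega^{-1}\otimes\widehat\Omega_A \]
is again a $\D$-module. In the same way we get $\D$-modules $M_j=\omega^{-1}\otimes\Omega_j$. Note that $M_1=E_0$. We put $M_0=0$.

\subsection{Cofreeness}

The next two lemmas are forms of cofreeness \cite[Theorem 3.4]{BSY}, \cite{RezkW}. We include the short arguments.

\begin{lemma}\label{perfection}
Let $A$ be a flat $E$-algebra and $R$ a perfect ring. Every ring map $\kappa(A)\to R$ lifts to a unique map of $\D$-rings $A_0\to E_0(R)$. The resulting map $\iota:A_0\to E_0(\kappa(A)^\perf)$ is a split injection of $E_0$-modules if $\kappa(A)$ is reduced.
\end{lemma}

\begin{proof}
The operation $\Psi$ is bijective on $E_0(R)$, so we may replace $A_0$ by its completed colimit along $\Psi$. This is pro-free with reduction $\kappa(A)^\perf$, hence formally \'etale over $E_0$. The lift therefore exists uniquely as an algebra map. It commutes with $P$ because it does so mod $\n$. The last claim can be checked mod $\m$.
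\end{proof}

\begin{lemma}\label{cofree}
Let $N$ be a $\D$-module that is pro-free over $E_0/p$, and suppose that $\varphi$ is bijective on $V=N/\m$.
\begin{enumerate}[(a)]
\item No nonzero $\D$-submodule of $N$ is contained in $\m N$.
\item If $M$ is a $\D$-module that is finite free over $E_0$, then $\RHom_\D(M,N)$ is the complex
\[ \Hom(M/\m,V)\xrightarrow{\ g\,\mapsto\, g\varphi-\varphi g\ }\Hom(M/\m,V). \]
\end{enumerate}
\end{lemma}

\begin{proof}
The ring $\bar S_r=S_r/\m S_r$ classifies deformations $G'$ in characteristic $p$ for which $\Frob^r$ lifts to an isogeny from the constant deformation to $G'$. By rigidity of quasi-isogenies, such a lift is unique, and over an Artinian ring it exists for large $r$. Hence $t:E_0/p\to\bar S_r$ is surjective, and $E_0/p=\lim_r\bar S_r$. The transition maps $\rho$ are given by precomposition with Frobenius.

The coinduced module $\Hom_{E_0}(\D,V)=\prod_r\bar S_r\otimes V$ has a $\D$-linear endomorphism $\partial$, defined by $(\partial f)(\gamma)=f(\varphi\gamma)-\varphi f(\gamma)$. In components,
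\[ \partial(v_r)_r=\bigl((\rho\otimes1)v_{r+1}-(1\otimes\varphi)v_r\bigr)_r. \]
This is surjective because $\rho$ is. Its kernel is isomorphic to $\lim_r\bar S_r\otimes V=V[[u]]$, because $\varphi$ is bijective. The canonical map $N\to\ker\partial$ is the identity mod $\m$, so it is an isomorphism. Both claims follow from this resolution of $N$ by coinduced modules.
\end{proof}

\section{Canonical coordinates}

In this section and the next, $F$ is separably closed with $[F:F^p]=p$. We put $L=F^\perf$, which is algebraically closed, and $O=E_0(L)$.

\subsection{The two types}

Let $A$ be a flat $E$-algebra with $\kappa(A)=F$, and regard $A_0$ as a subring of $O$ via $\iota$. Choose $x\in A_0$ lifting an element of $F\smallsetminus F^p$. Then $E_0[x]\to A_0$ is formally \'etale modulo each power of $\m$, and $\widehat\Omega_A=A_0\,dx$. Define $J\in S\otimes A_0$ by $P(dx)=J\,dx$.

\begin{proposition}\label{types}
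There is a unique $q\in\{1,h\}$ such that $J$ is a unit multiple of $J_q$. We call it the \textbf{type} of $A$.
\end{proposition}

\begin{proof}
Put $R=S\otimes A_0$, and let $R'$ be the completed base change of $A_0$ along $t:E_0\to S$. The operation $P$ linearizes to a map $R'\to R$ of pro-free $S$-algebras, which mod $\n$ is the Frobenius of $F$. So $R$ is free over $R'$ on $1,x,\dotsc,x^{p-1}$, and $R=R'[x]/(f)$ with $f$ monic of degree $p$. Computing $\Omega_{R/R'}$ in two ways gives $(J)=(f'(x))$. The coefficient of $x^{p-1}$ in $f'(x)$ is $p$. Thus, for any ideal $\mathfrak a\subset S$,
\[ J\in\mathfrak aR\implies p\in\mathfrak a. \]
By faithful flatness, the same holds with $R$ replaced by the regular local ring $S\otimes O$. We work in that ring and write $J=\alpha c$. Taking $\mathfrak a=(\alpha^2)$ shows that $\alpha\nmid c$. Taking $\mathfrak a=p\n$ shows that if $\beta\mid c$, then $J$ is a unit multiple of $p$. This is type $h$.

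Suppose that $\beta\nmid c$. Then $c$ is not a zero divisor mod $p=\alpha\beta$. Let $\bar c\in O/p$ be its reduction mod $\alpha$, which is nonzero. The module $O\otimes_{A_0}M(A)$ has a generator $e$ with $P(e)=ce$ and $\varphi(e)=\bar ce$. The universal isogeny $g$ over $S/p$ satisfies $\Frob\circ g=g^{(p)}\circ\Frob$. Pulling back $e$ along the two sides gives
\[ P(\bar c)\,c=c^p\,\bar c\quad\text{in }S\otimes O/p. \]
Cancelling $c$, we find that the ideal $(\bar c)\subset O/p$ is a $\D$-submodule. By Lemma \ref{cofree}(a), $\bar c$ is a unit. So $c$ is a unit, and this is type $1$.

Uniqueness holds because $\beta$ is not a unit when $h\ge2$.
\end{proof}

\subsection{Linearizing the power operations}

Let $A$ have type $q$. We regard $O[[z]]=\pi_0E(L)^\T$ as a $\D$-ring.

\begin{definition}
A \textbf{canonical coordinate} for $A$ is a map of $\D$-rings $\delta:A_0\to O[[z]]$ that equals $\iota$ at $z=0$, and for which the coefficient of $z$ in $\delta(x)$ is a unit.
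\end{definition}

\begin{proposition}\label{coordinate}
A canonical coordinate $\delta$ exists. If $L'\supset L$ is algebraically closed, every map of $\D$-rings $A_0\to E_0(L')[[z]]$ that equals $\iota$ at $z=0$ is $[a]^*\delta$ for a unique $a\in\Z_p$.
\end{proposition}

\begin{proof}
The completion of $O\otimes A_0$ along $\m$ and the kernel of multiplication is $O[[y]]$, where $y=1\otimes x-x\otimes1$. It is a $\D$-ring satisfying the congruence in (P3), and $P(y)=Jy+\dotsb$. We will identify it with $O[[z]]$.

First consider the linear term. The rank one $O$-module $N=\Omega_q^{-1}\otimes(y)/(y^2)$ is a $\D$-module, since $P$ multiplies a generator by the unit $J/J_q$. As $L$ is algebraically closed, $1-\varphi$ is surjective on $N/\m$ with kernel $\F_p$. By Lemma \ref{cofree}(b) and $p$-completeness, $\Hom_\D(E_0,N)$ is a copy of $\Z_p$ that generates $N$ over $O$. After rescaling $y$, we may therefore assume that
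\[ P(y)=J_qy+\dotsb,\qquad \Psi(y)=\lambda y+\dotsb. \]

Next we linearize rationally, as one does for $p$-adic dynamical systems \cite{Lubin}. For $j\ge2$ the operator $\lambda-\lambda^j\Psi$ is bijective on $O[1/p]$. Solving for one coefficient at a time gives a unique series $\ell=y+\dotsb\in O[1/p][[y]]$ with $\Psi\ell=\lambda\ell$. It also shows that a $\lambda$-eigenvector of $\Psi$ in $(y^2)$ is zero, and this remains true after tensoring with $S$. As $\Psi$ is central, $P\ell-J_q\ell$ is such an eigenvector, so $P\ell=J_q\ell$. Let $\ell_q(z)$ be the corresponding series for $E_0[[z]]$. Then $z'=\ell_q^{-1}(\ell)=y+\dotsb$ satisfies $P(z')=\Phi(z')$.

We claim that $z'$ is integral. If not, write $z'=w+by^j+\dotsb$, where $w\in O[y]$ has degree less than $j$, $j\ge2$, and $b\notin O$. Both $P(w)$ and $\Phi(w)$ are congruent to $w^p$ mod $\alpha$. Comparing coefficients of $y^j$ gives $J_qb-J_q^jP(b)\in\alpha S\otimes O$. With $c=J_q/\alpha$, this says
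\[ cb-\alpha^{j-1}c^jP(b)\in S\otimes O. \]
Multiply by the least power $p^m$ with $p^mb\in O$, and reduce mod $\alpha$. Since $m\ge1$, the product of $c$ and $p^mb$ vanishes in the domain $O/p$. Neither factor vanishes there, a contradiction. So $z\mapsto z'$ is an isomorphism of $\D$-rings $O[[z]]\cong O[[y]]$, and the map $A_0\to O[[y]]$ becomes a canonical coordinate.

Finally, any map as in the statement is $\delta$ followed by an endomorphism $g$ of the augmented $\D$-ring $E_0(L')[[z]]$ over $E_0(L')$. The linear coefficient $a$ of $g$ lies in $\Hom_\D(E_0,E_0(L'))=\Z_p$. The series $g(\ell_q)-a\ell_q$ is a $\lambda$-eigenvector in $(z^2)$, so it vanishes. Thus $g$ is determined by $a$, and $g=[a]^*$.
\end{proof}

\begin{definition}
A \textbf{translation structure of type $q$} on $F$ is an action of the formal group $\Gamma_q$ on $\Spec F$ whose coaction $\tau:F\to F[[z]]$ has nonzero linear term.
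\end{definition}

\begin{proposition}\label{translation}
The reduction mod $\m$ of a canonical coordinate is a translation structure.
\end{proposition}

\begin{proof}
Let $\tau:F\to L[[z]]$ be the reduction of $\delta$, and write $\tau(a)=\sum\tau_i(a)z^i$. It extends to $\tau^\perf:L\to R=L[[z]]^\perf$. Consider the two maps of $\D$-rings
\begin{gather*}
A_0\xrightarrow{\delta}O[[w]]\xrightarrow{E_0(\tau^\perf)}E_0(R)[[w]],\\
A_0\xrightarrow{\delta}O[[z]]\xrightarrow{z\mapsto z+_{\G_q}w}O[[z]][[w]]\xrightarrow{\iota}E_0(R)[[w]].
\end{gather*}
They agree at $w=0$ by Lemma \ref{perfection}. Apply Proposition \ref{coordinate} to an algebraic closure of the fraction field of $R$, regarded as an extension of $L$ via $\tau^\perf$. The second map is then $[a]^*$ of the first, for some $a\in\Z_p$. Specializing along $R\to L$ gives $a=1$. Mod $\m$, we obtain
\begin{equation}\label{cocycle}
\sum_i\tau^\perf(\tau_i(a))\,w^i=\sum_i\tau_i(a)\,(z+_{\Gamma_q}w)^i\qquad(a\in F).
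\end{equation}
In particular $b=\tau_i(a)$ has $\tau^\perf(b)\in L[[z]]$. If $b\notin F$, then $b^{p^j}\in F\smallsetminus F^p$ for some $j\ge1$, and $\tau(b^{p^j})$ has no linear term. This is impossible, because the nonzero derivation $\tau_1$ has kernel $F^p$. So $\tau$ lands in $F[[z]]$, and \eqref{cocycle} says that it is a coaction.
\end{proof}

\subsection{Constructing \texorpdfstring{$\Einf$}{E-infinity} rings}

Let $\tau$ be a translation structure of type $q$. The Tate module $T_p\Gamma_q$ is the spectrum of $\F_p[[z]]^\perf/(z)$. Reducing $\tau^\perf$ mod $z$ gives an action of this group scheme on $\Spec L$ over $F$. This action is a torsor. Indeed, the map
\begin{equation}\label{torsor}
L\otimes_FL\longrightarrow F[[z]]^\perf/(z)=L[z^{1/p^\infty}]/(z)
\end{equation}
sends $1\otimes x^{1/p^j}-x^{1/p^j}\otimes1$ to the uniformizer $(\tau(x)-x)^{1/p^j}$ of $F^{1/p^j}[[z^{1/p^j}]]$, and so is an isomorphism.

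\begin{proposition}\label{construction}
There is a flat $E$-algebra $A_\tau$ with residue field $F$ and the following properties.
\begin{enumerate}[(a)]
\item $M(A_\tau)\cong\pi_0A_\tau\otimes M_q$. Thus $A_\tau$ has type $q$. It has a canonical coordinate reducing to $\tau$.
\item If $A$ has type $q$ and a canonical coordinate reducing to $\tau$, then $A_0=\pi_0A_\tau$ as $\D$-subrings of $O$.
\item If $q=h$, then $\pi_0A_\tau/p=F[[u]]$ inside $O/p=L[[u]]$.
\end{enumerate}
\end{proposition}

\begin{proof}
The nerve of the action is a cosimplicial ring $[m]\mapsto F[[z_1,\dotsc,z_m]]$. Let $R^\bullet$ be its perfection. The nerve of the topological abelian group $\T$ gives a cosimplicial $E$-algebra $U^m=E^{\T^m}$, augmented over $E$. Its colimit along multiplication by $p$ is flat, with residue rings $\F_p[[z_1,\dotsc,z_m]]^\perf$. These are perfect, so their inclusions in $R^m$ lift to a cosimplicial map $U^\bullet\to E(R^\bullet)$. Define
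\[ Z^\bullet=E(R^\bullet)\otimes_{U^\bullet}E,\qquad A_\tau=\Tot Z^\bullet. \]
The $z_i$ form a regular sequence on $R^m$, so $Z^m$ is flat with $\pi_0Z^m=E_0(R^m)/(z_1,\dotsc,z_m)$. By \eqref{torsor}, $\kappa(Z^\bullet)$ is the Amitsur complex of $F\to L$. Hence $\pi_*Z^\bullet$ has no higher cohomology, $A_\tau$ is flat with residue field $F$, and
\begin{equation}\label{equalizer}
\pi_0A_\tau=\mathrm{eq}\bigl(O\rightrightarrows E_0(R^1)/(z)\bigr).
\end{equation}

For (b), Lemma \ref{perfection} shows that $E_0(\tau^\perf)\iota=\iota\delta$ as maps $A_0\to E_0(L[[z]]^\perf)$. Mod $z$ the target is $E_0(R^1)/(z)$, and $\delta$ becomes $\iota$. So $A_0$ lies in the equalizer \eqref{equalizer}. The inclusion is an isomorphism mod $\m$, hence an equality.

For (a), we work with fpqc sheaves on $E_0$-algebras in which $\m$ is nilpotent. Put $X=\Spf\pi_0A_\tau$, $\widetilde X=\Spf O$ and $\widetilde\G_q=\lim_p\G_q$. The values of $\widetilde X$ and $\widetilde\G_q$ on a ring depend only on its reduction mod $\m$. So $\tau^\perf$ defines an action of $\widetilde\G_q$ on $\widetilde X$. The nerve of the action of the subgroup $T_p\G_q$ is $\Spf\pi_0Z^\bullet$. This is also the \v Cech nerve of $\widetilde X\to X$, as one checks mod $\m$. Therefore
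\begin{equation}\label{quotient}
X=\widetilde X/T_p\G_q.
\end{equation}
Since $\widetilde\G_q$ is commutative, the quotient $\G_q=\widetilde\G_q/T_p\G_q$ acts on $X$. The coaction $\delta:\pi_0A_\tau\to(\pi_0A_\tau)[[z]]$ is the restriction of $E_0(\tau^\perf):O\to E_0(R^1)$ along the injections $\iota$. It is thus a map of $\D$-rings lifting $\tau$. Its linear term is an isomorphism of $\D$-modules $\widehat\Omega_{A_\tau}\cong\pi_0A_\tau\otimes\Omega_q$. This proves (a).

For (c), height one formal groups deform uniquely, so $\G_h\otimes E_0/p$ is the constant deformation of $\Gamma_h$. Mod $p$, the group $T_p\G_h$ and its action on $\widetilde X$ are therefore base changed from $\F_p$. So is the quotient \eqref{quotient}.
\end{proof}

\section{Obstruction theory}

\subsection{Free resolutions}

A \textbf{free resolution} of a flat $E$-algebra $A$ is a simplicial $E$-algebra $Q_\bullet$ over $A$, free in each degree on classes in $\pi_0$, such that $\pi_0Q_\bullet\to A_0$ is a resolution. One builds it a degree at a time, adjoining generators that surject onto $\pi_0$ of the matching object. Then $|Q_\bullet|\simeq A$, and $\widehat\Omega_{Q_\bullet}$ computes the completed cotangent complex of $A_0$.

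If $Q$ is free on a set $I$, then $M(Q)$ is the completion of $\bigoplus_I\pi_0Q\otimes\D$. To see this, let $N$ be a complete torsion-free $\pi_0Q$-module in $\D$-modules. The square-zero extension $\pi_0Q\oplus(\omega\otimes N)$ satisfies the congruence in (P3). Its sections correspond to maps $M(Q)\to N$, and by (P4) they also correspond to $I$-tuples in $\omega\otimes N$.

Completed free modules have the usual lifting property with respect to complete modules. Resolutions by them can therefore be used to compute $\Ext_\D(M_j,N)$ for complete $N$.

\subsection{The obstruction groups}

\begin{lemma}\label{shift}
Let $1\le j\le h$.
\begin{enumerate}[(a)]
\item For complete $\D$-modules $N$, there are natural isomorphisms
\[ \Ext^s_\D(M_j,\omega\otimes N)\cong\Ext^{s-1}_\D(M_{j-1},N). \]
\item If $N$ is complete and $P=0$ on $N$, then $\RHom_\D(M_j,N)=0$.
\item If $j\ge2$, then $\varphi$ is nilpotent on $M_j/\m$.
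\end{enumerate}
\end{lemma}

\begin{proof}
We work with augmented $E$-algebras, where suspension is $\Sigma B=E\otimes_BE$. Put $U_j=E^{B^{j+1}\Z_p}$, and let $\widetilde U_j$ be its colimit along multiplication by $p$. The cofiber of $U_j\to\widetilde U_j$ is
\[ Z_j=\colim_iE^{B^j\Z/p^i}. \]
We use this formula to define $Z_0$ as well. The algebra $\widetilde U_j$ is flat with perfect residue ring, so $\Sigma\widetilde U_j\simeq E$. Together with \eqref{EM}, this gives
\[ \Sigma^2U_j\simeq\Sigma Z_j\simeq Z_{j-1}. \]
The rings $\pi_0\widetilde U_j$ and $\pi_0Z_0$ have vanishing completed cotangent complex over $E_0$. Hence the completed cotangent complex of $\pi_0Z_{j-1}$, restricted to the augmentation, is $\Omega_{j-1}[1]$ for $j\ge2$ and zero for $j=1$. This identification is natural for ring maps, so it respects $P$.

For an augmented free algebra $Q$, choose the generators in the augmentation ideal $I(Q)\subset\pi_0Q$, and put $\bar M(Q)=E_0\otimes_{\pi_0Q}M(Q)$. The algebra $\Sigma^2Q$ is free on the suspended generators, hence on classes of degree zero by periodicity. On $\pi_0$, the unit $Q\to\Omega^2\Sigma^2Q$ is a map to the square-zero extension $E_0\oplus(\omega\otimes I(\Sigma^2Q))$. It gives natural $\D$-linear maps
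\begin{equation}\label{suspension}
\bar M(Q)\longrightarrow I(\Sigma^2Q)\longrightarrow\omega\otimes\bar M(\Sigma^2Q),
\end{equation}
which take generators to generators. Both $\bar M(Q)$ and $\bar M(\Sigma^2Q)$ are completed free modules, so we get a natural isomorphism
\begin{equation}\label{adjunction}
\Hom_\D(\bar M(\Sigma^2Q),N)\cong\Hom_\D(\bar M(Q),\omega\otimes N).
\end{equation}

Let $Q_\bullet$ be a free resolution of $U_j$. Since $\pi_0U_j$ is a power series ring, $\bar M(Q_\bullet)$ resolves $M_j$. We claim that $\Sigma^2Q_\bullet$ is a free resolution of $Z_{j-1}$. Suspensions are cogroups, so $H_\bullet=\kappa(\Sigma^2Q_\bullet)$ is a simplicial Hopf algebra. By (P4), the first map in \eqref{suspension} identifies its primitives with $V_\bullet=\bar M(Q_\bullet)/\m$. Also by (P4), the coradical filtration of $H_\bullet$ has graded pieces $(V_\bullet^{\otimes a})^{\Sigma_a}$. The simplicial vector space $V_\bullet$ is homotopy equivalent to the constant one on $M_j/\m$. So each graded piece has homotopy only in degree zero. The same then holds for $H_\bullet$ and for $\pi_0\Sigma^2Q_\bullet$. As $|\Sigma^2Q_\bullet|\simeq Z_{j-1}$, the claim follows.

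Consequently the only homology of $\bar M(\Sigma^2Q_\bullet)$ is $M_{j-1}$, in degree one. Now \eqref{adjunction} gives (a). If $P=0$ on $N$, then $N\cong\omega^j\otimes N$, so (b) follows by applying (a) $j$ times. The filtration also shows that $M_j/\m$ embeds in the augmentation ideal of $\kappa(Z_{j-1})$, with $\varphi$ acting as the $p$th power. For $j\ge2$ this is a nil ideal, because $\Gamma_{j-1}$ is connected. This proves (c).
\end{proof}

For the rest of the section, $A$ is a flat $E$-algebra with residue field $F$ and type $q$. By Propositions \ref{coordinate}, \ref{translation} and \ref{construction}(b), its $\D$-ring $A_0$ is $\pi_0A_\tau$ for some $\tau$.

\begin{proposition}\label{ext}
Let $Y$ be a profinite set, and let $N$ be $\Cts(Y,A_0)$ or $\Cts(Y,O)$. For $r\ge1$,
\[ \Ext^s_\D(M_q,\omega^{r-1}\otimes N)\cong
\begin{cases}\Cts(Y,\Z_p)&\text{if }(s,r)=(q-1,q),\\0&\text{otherwise.}\end{cases} \]
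This is natural in $Y$ and compatible with the inclusion $A_0\subset O$.
\end{proposition}

\begin{proof}
By Lemma \ref{shift}(a), it is enough to show that
\[ \RHom_\D(M_1,N)\simeq\Cts(Y,\Z_p),\qquad \RHom_\D(M_j,N)=0\quad(2\le j\le q). \]
We may check this mod $p$. For $N=\Cts(Y,O)$, apply Lemma \ref{cofree}(b). On $\Cts(Y,L)$, the map $1-\varphi$ is surjective with kernel $\Cts(Y,\F_p)$, which settles $j=1$. For $j\ge2$, Lemma \ref{shift}(c) shows that $g\mapsto g\varphi-\varphi g$ is the difference of commuting nilpotent and invertible operators, so it is invertible.

It remains to show that $\RHom_\D(M_j,N')=0$ for $1\le j\le q$, where $N'=\Cts(Y,O/A_0)/p$. This module is pro-free over $E_0/p$, with reduction $V=\Cts(Y,L/F)$. On $V$ the operator $\varphi$ is surjective and locally nilpotent. So $\Psi:N'\to N'$ is a split surjection of $E_0$-modules.

We claim that $\RHom_\D(M_j,\ker\Psi)=0$. For $j=1$, the central element $\Psi$ acts as $1$ on the source and as $0$ on the target. If $j\ge2$, then $q=h$, and $N'=V[[u]]$ by Proposition \ref{construction}(c). Here $P$ acts on the coefficients $V$ through $\varphi$. Thus $\ker\Psi$ has a finite filtration by the submodules $\ker(\varphi^i|_V)[[u]]$, with $P=0$ on the quotients, and Lemma \ref{shift}(b) applies.

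By the claim, we may replace $N'$ by $\lim_\Psi N'$. This is pro-free over $E_0/p$ with reduction $\lim_\varphi V$, because the tower is split. Both $\varphi$ and $1-\varphi$ are bijective on this reduction. The vanishing now follows from Lemma \ref{cofree}(b), as in the first paragraph.
\end{proof}

\subsection{Spaces of maps}

For a map of $\D$-rings $f:A_0\to B_0$, let $\Maps_E(A,B)_f$ be the space of $E$-algebra maps inducing $f$.

\begin{thm}\label{maps}
\hfill
\begin{enumerate}[(a)]
\item Let $B$ be a flat $E$-algebra whose $\D$-ring $B_0$ is $\Cts(Y,A_0)$ or $\Cts(Y,O)$, and let $f:A_0\to B_0$ be the inclusion of constant functions. Then
\[ \Maps_E(A,B)_f\simeq K(\Cts(Y,\Z_p),q+1). \]
In particular this space is nonempty and connected.
\item A generator of $\LL_A=\pi_{q+1}\Maps_E(A,E(L))_\iota$ determines a map $A\to E(L)^\T$. Taking $\pi_0$ gives a $\Z_p^\times$-equivariant bijection from generators to canonical coordinates.
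\end{enumerate}
\end{thm}

\begin{proof}
Let $Q_\bullet$ be a free resolution of $A$. For any flat $E$-algebra $B$, a map of $\D$-rings $f$ selects a component of each $\Maps_E(Q_i,B)$, and $\Maps_E(A,B)_f$ is the totalization of these components. Their odd homotopy groups vanish. Their $\pi_{2r}$ consists of the lifts to $\pi_0B^{S^{2r}}=B_0\oplus(\omega^r\otimes B_0)$. These are the maps $M(Q_i)\to\omega^{r-1}\otimes B_0$ that are linear over $\pi_0Q_i$ and $\D$.

The completed cotangent complex of $A_0$ is $\widehat\Omega_A$. By Proposition \ref{construction}(a), the completed base change of $M(Q_\bullet)$ to $B_0$ is thus a completed free resolution of $B_0\otimes M_q$. So the cohomotopy groups of our cosimplicial space are
\[ \pi^s\pi_{2r}=\Ext^s_\D(M_q,\omega^{r-1}\otimes B_0). \]
Totalize its Postnikov tower. The obstructions to finding a point lie in $\pi^{2r+1}\pi_{2r}$, and $\pi^s\pi_{2r}$ contributes to $\pi_{2r-s}$. In the situation of (a), Proposition \ref{ext} leaves a single group, in degree $2q-(q-1)=q+1$. This proves (a).

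For (b), take $B=E(L)^\T$ and let $f=\delta$ be a canonical coordinate. The ideal $zO[[z]]$ has a complete filtration with quotients $\Omega_q^{\otimes i}\otimes O$ for $i\ge1$. These contribute nothing to the cohomotopy groups. For $q=1$ this is Lemma \ref{shift}(a). For $q=h$ it follows from Lemma \ref{shift}(b), since $P$ vanishes on them mod $p$. Hence $\delta$ is realized by an $E$-algebra map, which is adjoint to a map
\[ \T\to\Maps_E(A,E(L))_\iota\simeq\T \]
of some degree $b\in\Z_p$. By Proposition \ref{coordinate}, the evaluation map $A\to E(L)^\T$ induces $[a]^*\delta$ for some $a\in\Z_p$. Then $\delta=[ab]^*\delta$, so $a$ is a unit. Thus generators give canonical coordinates, and both sets are $\Z_p^\times$-torsors.
\end{proof}

\section{\texorpdfstring{$p$}{p}-divisible groups and \texorpdfstring{$\Einf$}{E-infinity} structures}

\subsection{Separably closed fields}

Suppose still that $F$ is separably closed. By Lazard's theorem we may choose an isomorphism $\HH\cong\Gamma\otimes F$. It makes every point of $\M(F,\HH)$ an $E$-algebra.

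\begin{lemma}\label{dictionary}
Translation structures of type $q$ correspond bijectively to isomorphism classes of pairs $(\X,e)$, where $\X$ is a nondegenerate extension of type $q$ and $e$ generates $T_p\X^\et$. Replacing $\tau$ by $[a]^*\tau$ replaces $e$ by $a^{-1}e$. No $\X[p^j]$ has a nontrivial automorphism that is the identity on $\X^0[p^j]$.
\end{lemma}

\begin{proof}
An extension of $\Q_p/\Z_p$ by $\Gamma_q\otimes F$ is the same as a compatible system of $\Gamma_q[p^j]$-torsors $T_j$, where $T_j\subset\X[p^j]$ is the fiber over $e$. Let $d$ be the order of $\Gamma_q[p]$. Over $L$, the ring of functions on $T_j$ becomes $L[z]/(z^{d^j})$. Choose a function $b$ on $T_j$ with nonzero linear term there. Then
\[ T_j=\Spec F[b]/(b^{d^j}-b_0)\quad\text{for some }b_0\in F, \]
and $T_1$ corresponds to the subring generated by $b^{d^{j-1}}$. Each of $T_j$ and $T_1$ is reduced exactly when $b_0\notin F^p$, and in that case $T_j=\Spec F^{1/d^j}$. This scheme has no nontrivial automorphisms over $F$. So pairs $(\X,e)$ correspond to $T_p\Gamma_q$-torsor structures on $\Spec L\to\Spec F$.

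A translation structure gives such a torsor structure by \eqref{torsor}. Conversely, a torsor structure consists of compatible coactions
\[ F^{1/d^j}\to F^{1/d^j}[z^{1/d^j}]/(z). \]
Transporting them along the $d^j$th power map gives compatible coactions $F\to F[z]/(z^{d^j})$ with nonzero linear term. The two constructions are inverse to each other. The effect of $[a]^*$ is seen by using multiplication by $a$ to compare the fibers over $a^{-1}e$ and $e$.

Finally, let $g$ be an automorphism as in the statement, acting by $a$ on $\X^\et[p^j]$. Then $a^{-1}g$ preserves $T_j$, so it is the identity on $T_j$, which generates $\X[p^j]$. Thus $g=a$, and restricting to $\X^0[p^j]$ gives $a=1$.
\end{proof}

\begin{proposition}\label{closed case}
Theorem \ref{main moduli} holds for separably closed $F$, and $\LL_A\cong\LL$ naturally.
\end{proposition}

\begin{proof}
Propositions \ref{types}, \ref{coordinate} and \ref{translation} attach to $A\in\M(F,\HH)$ a type and a $\Z_p^\times$-orbit of translation structures. By Lemma \ref{dictionary}, this is a nondegenerate extension $\X$. Every $\X$ arises, by Proposition \ref{construction}(a). Two rings with the same $\X$ have the same $\D$-ring by Proposition \ref{construction}(b), and are then equivalent by Theorem \ref{maps}(a).

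An automorphism of $A$ over the identity of $(F,\HH)$ is an $E$-algebra map, and is the identity on $\pi_0$ by Lemma \ref{perfection}. So the component of $A$ is $K(\LL_A,q+2)$. Theorem \ref{maps}(b) and Lemma \ref{dictionary} identify $\LL_A$ with the dual of $T_p\X^\et$.

For naturality, we must see that nothing depends on the isomorphism $\HH\cong\Gamma\otimes F$. The operation $P:B_0\to B^0(B\Sigma_p)/(\mathrm{transfers})$ is defined for any flat ring $B$. Let $E(L,\HH)$ be the $E$-theory of $\HH\otimes L$. A canonical coordinate is a map of homotopy ring spectra $A\to E(L,\HH)^\T$ that commutes with $P$, induces the inclusion of residue pairs at the base point, and has invertible linear term. Also $\Spf\kappa(E(L,\HH)^\T)=\Lambda^q\HH\otimes L$. These descriptions do not involve $\Gamma$.
\end{proof}

\subsection{Galois descent}

Now let $F$ be any field with $[F:F^p]=p$. Let $F^s$ be a separable closure, $L$ its perfection, and
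\[ F^{(m)}=(F^s)^{\otimes_F(m+1)}=\Cts(G_F^m,F^s). \]

If $A$ is flat, finite \'etale $\kappa(A)$-algebras lift uniquely to $A_0$, and then to $\Einf$ $A$-algebras \cite[\S7.5]{HA}. Passing to filtered colimits, an ind-finite-\'etale $\kappa(A)$-algebra $R$ lifts to a flat $A$-algebra $A_R$, with
\[ \Maps_A(A_R,B)\simeq\Hom_{\kappa(A)}(R,\kappa(B)) \]
for flat $A$-algebras $B$. This makes $\M(F^{(\bullet)},\HH)$ a cosimplicial space.

\begin{lemma}\label{descent}
The map $\M(F,\HH)\to\Tot\M(F^{(\bullet)},\HH)$ is an equivalence.
\end{lemma}

\begin{proof}
A point of the target is a cosimplicial flat ring $A^\bullet$ with residue pair $(F^{(\bullet)},\HH)$. For the $I_h$-adic filtration, the associated graded of $\pi_*A^m$ is polynomial on $p,v_1,\dotsc,v_{h-1}$ over $F^{(m)}[u^{\pm1}]$, where $|u|=2$. Each graded piece is thus a descent datum for $F\to F^s$, and has no higher cohomology. By completeness, the same holds for $\pi_*A^\bullet$.

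So $A=\Tot A^\bullet$ is even, and $\pi_*A$ has a complete filtration whose associated graded becomes that of $\pi_*A^0$ after extension to $F^s$. It follows that $A$ is flat with residue pair $(F,\HH)$, and that $A_{F^{(\bullet)}}\to A^\bullet$ is an equivalence. The same calculation shows that $A'\simeq\Tot A'_{F^{(\bullet)}}$ for every $A'\in\M(F,\HH)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main moduli}]
By the last claim of Lemma \ref{dictionary}, a $G_F$-invariant class in $\N_q(F^s,\HH)$ carries a unique descent datum. This is continuous, because each $\X[p^j]$ is rigid and defined over a finite extension. So $\N_q(F,\HH)=\N_q(F^s,\HH)^{G_F}$. By Proposition \ref{closed case}, it remains to compute the part of $\M(F,\HH)$ lying over a given invariant class $[A]\in\pi_0\M(F^s,\HH)$.

We first show that the two base changes of $A$ to $F^{(1)}$ are equivalent. One of them is $B=\Cts(G_F,A)$. We need a map $A\to B$ over the map of residue pairs $a\mapsto(g\mapsto ga)$. Fix an $E$-algebra structure on $A$, and give $B$ the one induced by this map of pairs. Lemma \ref{perfection} provides a map of $\D$-rings
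\[ f:A_0\to E_0(\Cts(G_F,L))\supset B_0. \]
Let $B_g$ be the fiber of $B$ at $g\in G_F$. Since $[A]$ is invariant, $f$ lands in $\pi_0B_g$ after evaluation at $g$. The map
\[ E_0(\Cts(G_F,L))/B_0\longrightarrow\prod_gE_0(L)/\pi_0B_g \]
is injective, being a map of pro-free modules that is injective mod $\m$. So $f$ lands in $B_0$. It extends to an isomorphism of $\D$-rings $\Cts(G_F,A_0)\cong B_0$, since $P$ fixes idempotents. Theorem \ref{maps}(a) now gives the required map.

The components of $\M(F^{(m)},\HH)$ containing the base changes of $A$ therefore form a cosimplicial subspace. By Theorem \ref{maps}(a), its $m$th term is
\[ K(\Cts(G_F^m,\LL),q+2). \]
Evaluating at points of $G_F^m$ and using the naturality in Proposition \ref{closed case}, we identify its $\pi_{q+2}$ with the continuous cochain complex of $\LL$. This complex has no cohomology above degree one, because $G_F$ has $p$-cohomological dimension at most one \cite[II.2.2]{Serre}. The obstruction to a point of the totalization lies in $H^{q+3}$, so it vanishes. The homotopy groups of the totalization are $\pi_i=H^{q+2-i}_{cts}(G_F,\LL)$ for $i\ge0$. In particular it is connected. Lemma \ref{descent} completes the proof.
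\end{proof}

\subsection{Localized \texorpdfstring{$E$}{E}-theory}

\begin{proof}[Proof of Theorem \ref{main LE}]
Take $h=n-1$ and $F=k((u_{n-1}))$. An $\Einf$ ring with underlying ring spectrum $LE$ is flat with residue pair $(F,\HH)$. Conversely, let $A\in\M(F,\HH)$. Lift the identity of $F$ to a map from the Cohen ring $Wk((u_{n-1}))^\wedge_p$ to $A_0$. By \cite[Theorem 1.1]{V}, this lift and the formal group of $A$ are classified by a local map $\pi_0LE\to A_0$. Both rings are complete regular local of dimension $h$, with maximal ideal $I_h$ and residue field $F$, so the map is an isomorphism. By Landweber exactness, $A\simeq LE$ as homotopy ring spectra. The set to be classified is therefore $\pi_0\M(F,\HH)/\Aut(F,\HH)$, and the bijection follows from Theorem \ref{main moduli}.

The operation $P$ on $A_0$ determines the one on $\pi_0A_{F^s}$, since ring maps extend uniquely over \'etale extensions once their reductions are given. It thus determines the canonical coordinates, and hence $\X$. This proves the last claim of the theorem.

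To see that type $h$ occurs, write $\Lambda^h\HH$ as the twist of $\mu_{p^\infty}$ by a character $\chi$ of $G_F$. The Kummer extension of $\Q_p/\Z_p$ by $\mu_{p^\infty}$ attached to $u_{n-1}$ has $T_1=\Spec F(u_{n-1}^{1/p})$. Its twist by $\chi$ is a nondegenerate extension of type $h$.

Finally, let $\X=\G^u[p^\infty]\otimes F$. Over $k[[u_{n-1}]]$, the $p$-series of $\G^u$ has leading term $u_{n-1}z^{p^h}$, up to a unit, and Weierstrass degree $p^n$. So $\X[p]\smallsetminus\X^0[p]$ is cut out by an Eisenstein polynomial, and $\X$ is nondegenerate of type $1$. Choose a generator $e$ of $T_p\X^\et$ over $F^s$, and let $\tau$ be the corresponding translation structure.

Give $LE$ the $\Einf$ structure coming from $E_n$, and let $A$ be its base change to $F^s$. The flat $A$-algebra $A\otimes_{E_n}E_n^{B\Z/p^j}$ represents $\G^u[p^j]\otimes A_0$ on $\pi_0$. Split off the component over $e$ and take the colimit over $j$. The result is a flat $A$-algebra with residue field $L$, so it is $E(L)$. Thus $\iota$ makes $\Spf O$ a $T_p\G_1$-torsor over $\Spf A_0$, lifting the torsor of $(\X,e)$. As $O$ is formally \'etale over $E_0$, the action is determined by its reduction, so it is the action in \eqref{quotient}. Hence $A_0=\pi_0A_\tau$ inside $O$, and the invariant of this $\Einf$ structure is $\X$.
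\end{proof}

\end{document}
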